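\documentclass[10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{them}{Theorem}[section]
\newtheorem{prop}[them]{Proposition}
\newtheorem{lem}[them]{Lemma}
\newtheorem{cor}[them]{Corollary}
\newtheorem*{thfr}{Th\'eor\`eme}
\theoremstyle{definition}
\newtheorem{defn}[them]{Definition}

\newcommand{\zz}{\mathbb Z}
\newcommand{\rr}{\mathbb R}
\newcommand{\cc}{\mathbb C}
\newcommand{\ff}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\TT}{\mathbb T}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\fS}{\mathfrak S}
\DeclareMathOperator{\Emb}{Emb}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator*{\hocolim}{hocolim}

\title{$S^1$-Bundles over Topological Symplectic Manifolds\\
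and the Four-Sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that $S^4$ has no topological symplectic structure. The proof
constructs, from configurations of symplectic balls, a substitute for the
anticanonical $S^1$-bundle on any closed topological symplectic
four-manifold.
\end{abstract}

\begin{center}
\bf $S^1$-Fibr\'es sur les vari\'et\'es symplectiques topologiques\\
et la sph\`ere de dimension quatre
\end{center}

\subsection*{Version fran\c caise abr\'eg\'ee}

Soit $M$ une vari\'et\'e symplectique topologique ferm\'ee et connexe de
dimension quatre. Ses changements de cartes sont localement des limites
uniformes de plongements symplectiques. On pr\'esente $M$ par une
cat\'egorie de petites boules. Dans chacune d'elles, l'espace des triplets
de boules disjointes assez grandes a le type d'homotopie de $U(2)$. On en
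d\'eduit un $S^1$-fibr\'e sur $M$, qui est le fibr\'e anticanonique dans
le cas lisse. La permutation des trois boules fournit une obstruction.

\begin{thfr}
Si $H^2(M,\ff_3)=0$, alors $\chi(M)$ est divisible par $3$. En
particulier, $S^4$ n'admet aucune structure symplectique topologique.
\end{thfr}

\medskip\centerline{\rule{2cm}{0.2mm}}

\section{Introduction}

We look for characteristic classes of manifolds which are symplectic only
in the $C^0$ sense.

Call a homeomorphism between open subsets of $\rr^{2n}$ \emph{symplectic}
if every point has a neighbourhood on which it is a uniform limit of
smooth symplectic embeddings. By the Gromov--Eliashberg theorem, a
diffeomorphism with this property preserves the symplectic form. A
\emph{topological symplectic manifold} is a topological manifold with an
atlas whose transition maps are symplectic homeomorphisms;
compare~\cite{OM,HLS}. Definitions that require global approximations
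give a smaller class of manifolds, to which our results also apply.

A well-known question, usually attributed to Hofer, asks whether $S^4$ has
such a structure (see \cite[Chapter~14]{MS}). A smooth symplectic structure
on $S^4$ is ruled out by the class of the symplectic form, and also by the
absence of an almost complex structure. Both arguments differentiate the
transition maps. The closest earlier result known to us is due to
Cristofaro-Gardiner and Zhang~\cite{CZ}, who show that a topological
symplectic manifold has a bi-Lipschitz structure. This excludes some
non-smoothable four-manifolds, but cannot exclude a smooth one.

We show that the answer for $S^4$ is no. More generally, a closed connected
topological symplectic four-manifold with $H^2(M,\ff_3)=0$ has Euler
characteristic divisible by $3$ (Theorem~\ref{main}). We also show that
symplectic homeomorphisms between closed symplectic four-manifolds preserve
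the first Chern class (Corollary~\ref{chern}).

Our construction resembles that of Behrend and Xu~\cite{BX}. They obtain the Chern class
of an $S^1$-bundle over a stack on the nerve of a presentation, from a
pseudo-connection, which need not be invariant under the arrows. When an
object cannot be described on a given presentation, they change the
presentation. Here the non-invariant data are smooth approximations of the
transition maps, and we replace the groupoid of the atlas by a category of
balls. We obtain an $S^1$-bundle over the homotopy type of the stack
$M\times B\fS_3$, and the obstruction is found on its total space. As no
differential forms are available, the theorems of~\cite{BX} do
not apply here.

The geometric input is Gromov's packing obstruction. In a ball of capacity
$1$, three disjoint balls of capacity greater than $1/3$ cannot be centred
on one pseudo-holomorphic line. Up to homotopy they therefore determine a
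complex frame, and this description of a frame needs no derivatives. To
make it precise we rely on theorems of Pinsonnault~\cite{P} and of Anjos,
K\k{e}dra and Pinsonnault~\cite{AKP}. Posets of balls are familiar from
embedding calculus~\cite{W}, and the use of Steenrod powers against complex
structures on spheres goes back to Borel and Serre~\cite{BS}. The argument
is four-dimensional, and says nothing about $S^{2n}$ for $n\geq3$.

\section{Balls and lines}

Throughout, \emph{equivalence} means weak homotopy equivalence, and
\emph{contractible} means weakly contractible. Everything in this section
is smooth.

Let $B(a)=\{z\in\cc^2:\pi|z|^2\le a\}$ be the ball of capacity $a$, and
$B^\circ(a)$ its interior. For a symplectic four-manifold $W$, let
$\Emb_k(a,W)$ be the space of $k$-tuples of symplectic embeddings
$B(a)\to W$ with disjoint images, in the $C^\infty$ topology. Each such
embedding extends to a slightly larger ball. Put
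$$\cE_k(a,W)=\Emb_k(a,W)/U(2)^k .$$
The group $\fS_k$ acts by relabelling. Taking centres gives an equivariant
map from $\cE_k(a,W)$ to the ordered configuration space $\Conf_k(W)$.

Let $\PP=\cc P^2$, with the Fubini--Study form $\omega$ giving lines area
$1$. Let $G=PU(3)$, with diagonal torus $\TT$. Denote the coordinate points
by $p_0,p_1,p_2$, and put $\mu_i=1-|z_i|^2/|z|^2$. Then
$D_i(a)=\{\mu_i\le a\}$ is a standard ball of capacity $a$ centred at
$p_i$. These three balls are disjoint for $a<1/2$. The complement of
$L_\infty=\{z_0=0\}$ is $U(2)$-equivariantly symplectomorphic to
$B^\circ(1)$.

We call $(k,a)$ \emph{admissible} if $k=1$ and $0<a<1$, or if $k=3$ and
$1/3<a<1/2$. The balls $D_i(a)$, $i<k$, then define a point
$x_k\in\cE_k(a,\PP)$. Its orbit $Gx_k$ is $\PP$ for $k=1$, and $G/\TT$ for
$k=3$.

\begin{them}[\cite{P} for $k=1$, \cite{AKP} for $k=3$]\label{cited}
If $(k,a)$ is admissible, then $\cE_k(a,\PP)$ has the weak homotopy type of
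$\PP$ for $k=1$, and of $G/\TT$ for $k=3$.
\end{them}

(These references divide by the full symplectomorphism group of each ball.
That group is equivalent to $U(2)$, see~\cite{LP}, so the homotopy type is
the same.)

It follows that \emph{the inclusion $Gx_k\to\cE_k(a,\PP)$ is an
equivalence}. Indeed, its composite with the centre map to $\PP^k$ is
surjective on integer cohomology. So the inclusion induces surjections
between isomorphic finitely generated groups, and these are isomorphisms.
Both spaces are simply connected and of finite type, so Whitehead's theorem
applies.

To pass from $\PP$ to a ball we remove a line. We use Gromov's description
of lines (\cite{G}; see also \cite{MS2,S}). For every $\omega$-tame almost
complex structure $J$, the $J$-holomorphic spheres of degree one, called
\emph{$J$-lines}, are embedded and form a compact four-manifold. Those
through a given point form a two-sphere in this manifold, and the spheres
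of two distinct points meet transversally in one point. All these moduli
spaces are cut out transversally, so they vary smoothly with $J$.

Let $\cL$ be the space of embedded symplectic spheres of degree one in
$\PP$. For admissible $(k,a)$, let $\cL_a\subset\cL$ consist of those
disjoint from the $D_i(a)$, $i<k$.

\begin{lem}\label{lines}
\begin{enumerate}
\item The inclusion of the dual plane $\PP^\vee\to\cL$ is an equivalence.
\item For $k=1$, the space $\cL_a$ is contractible.
\item For $k=3$, the space $\cL_a$ is non-empty and every orbit map
$\TT\to\cL_a$ is an equivalence.
\end{enumerate}
\end{lem}

\begin{proof}
We treat (1), which is due to Gromov, as the case $k=0$, with no balls. Let
$b>a$ be admissible. Let $\cJ_b$ be the contractible space of tame
structures which are standard on the $D_i(b)$, $i<k$. Let $\cM_b$ be the
space of pairs $(J,L)$, where $J\in\cJ_b$ and $L$ is a $J$-line missing the
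$p_i$, $i<k$.

On $D_i(b)\setminus\{p_i\}$ we have $\omega=d(\mu_i\alpha)$. Here $\alpha$
is the standard contact form of $S^3$, with period $1$ on Hopf circles,
pulled back along the rays from $p_i$. The forms $d\alpha$ and
$d\mu_i\wedge\alpha$ are non-negative on complex lines. By Stokes' theorem,
a $J$-line through $p_i$ has area at least $b$ in $D_i(b)$. For $k=3$ we
have $3b>1$, so no $J$-line contains all three points.

Hence the spheres of $J$-lines through the $p_i$ have only transverse
double points. By Ehresmann's theorem $\cM_b\to\cJ_b$ is a fibration. Thus
$\cM_b$ is equivalent to the fibre over the standard structure, which is
$\PP^\vee$, $\cc^2$ or $(\cc^*)^2$ for $k=0,1,3$. In the last case $\cM_b$
is connected, so all orbit maps $\TT\to\cM_b$ are homotopic, and they are
equivalences.

Let $\cM_b'\subset\cM_b$ consist of the pairs with $L\in\cL_b$. The
forgetful map $\cM'_b\to\cL_b$ is a fibration. Its fibre is the space of
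$J\in\cJ_b$ preserving the tangent bundle of a given symplectic surface
disjoint from the balls, and is contractible. So this map is an
equivalence. For $k=0$ this proves (1).

Now choose an increasing diffeomorphism $h:(0,b]\to(a,b]$ which is the
identity near $b$. Replacing $\mu_i$ by $h(\mu_i)$ along rays defines a
$\TT$-equivariant diffeomorphism
$$\Psi:\PP\setminus\{p_i:i<k\}\longrightarrow
\PP\setminus\textstyle\bigcup_{i<k}D_i(a),$$
equal to the identity outside the $D_i(b)$. Inside $D_i(b)$, the form
$$\Psi^*\omega=h'(\mu_i)\,d\mu_i\wedge\alpha+h(\mu_i)\,d\alpha$$
is positive on complex lines. So $(J,L)\mapsto\Psi(L)$ is an equivariant
map $\cM_b\to\cL_a$. On $\cM'_b$ it is the forgetful map.

Every compact subset of $\cL_a$ lies in some $\cL_b$ with $b>a$. Therefore
every map from a sphere to $\cL_a$ factors, up to homotopy, through some
$\cM_b$. This proves (2), and shows for $k=3$ that $\cL_a$ is non-empty and
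connected.

For $k=3$, fix $L\in\cL_a$. For $b$ close to $a$, lift $L$ to $\cM_b'$.
The orbit map of $L$ factors as
$$\TT\longrightarrow\cM'_b\subset\cM_b\longrightarrow\cL_a,$$
and $\TT\to\cM_b$ is an equivalence. By the previous paragraph the orbit
map is surjective on homotopy groups. A class which dies in $\cL_a$ dies in
some $\cL_b$, hence in $\cM'_b$ and in $\cM_b$, so it is zero.
\end{proof}

\begin{prop}\label{balls}
\begin{enumerate}
\item If $0<a<t$, then $\cE_1(a,B^\circ(t))$ is contractible.
\item If $t/3<a<t/2$, then $\cE_3(a,B^\circ(t))$ is non-empty, and every
orbit map $U(2)\to\cE_3(a,B^\circ(t))$ is an equivalence.
\end{enumerate}
\end{prop}

\begin{proof}
Rescale so that $t=1$. Let $\cI_k\subset\cE_k(a,\PP)\times\cL$ consist of
the pairs in which the sphere is disjoint from the balls. By symplectic
isotopy extension, for balls and for closed symplectic surfaces, both
projections are Serre fibrations. The fibre over $x_k$ is $\cL_a$, and the
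fibre over $L_\infty$ is $\cE_k(a,B^\circ(1))$.

Let $k=1$. By Lemma~\ref{lines}(2), the inclusion of the $G$-orbit of
$(x_1,L_\infty)$ in $\cI_1$ is an equivalence. This orbit projects
homeomorphically onto $\PP^\vee$. By Lemma~\ref{lines}(1), the map
$\cI_1\to\cL$ is an equivalence, so its fibre is contractible.

Let $k=3$ and $L\in\cL_a$. The orbit map of $(x_3,L)$ sends the fibration
$\TT\to G\to G/\TT$ to $\cL_a\to\cI_3\to\cE_3(a,\PP)$. It is an equivalence
on fibre and base, hence on total spaces. So $\cI_3$ is connected, and
every orbit map $G\to\cI_3$ is an equivalence. The fibre over $L_\infty$
is non-empty because $\cL$ is connected. The orbit map of any of its points
sends $U(2)\to G\to\PP^\vee$ to $\cE_3(a,B^\circ(1))\to\cI_3\to\cL$. It is
an equivalence on total space and base, hence on fibres.
\end{proof}

\begin{cor}\label{frame}
Let $t/3<a<t/2$ and $\cE=\cE_3(a,B^\circ(t))$. Then $\fS_3$ acts trivially
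on $H_1(\cE,\zz)=\pi_1(\cE)=\zz$. The map $\cE\to\Conf_2(B^\circ(t))\simeq
S^3$ given by the first two centres is an isomorphism on $\pi_m$ for all
$m\geq2$.
\end{cor}

\begin{proof}
Relabelling takes one orbit map to another, and all orbit maps are
homotopic. The composite $U(2)\to\cE\to S^3$ is $g\mapsto gv$ for a unit
vector $v$, which is a homeomorphism on $SU(2)$.
\end{proof}

\section{Presentations by balls}

Let $M$ be a closed connected topological symplectic four-manifold, with a
metric. Choose a finite atlas $\phi_i:O_i\to\rr^4$. After shrinking the
$O_i$, the Lebesgue number lemma gives $\delta>0$ with the following
property. Every compact set $D$ of diameter less than $\delta$ lies in
some $O_i$; and whenever $D\subset O_i\cap O_j$, the map
$\phi_i\phi_j^{-1}$ is a uniform limit of symplectic embeddings on a
neighbourhood of $\phi_j(D)$.

\begin{defn}
A \emph{ball of capacity $t$} in $M$ is a subset $D$ of diameter less than
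$\delta$ such that, for some $j$, we have $D\subset O_j$ and $\phi_j(D)$
is the image of a symplectic embedding of $B(t)$. We then call $D$
\emph{$j$-smooth}. Its interior is denoted by $D^\circ$.
\end{defn}

\begin{lem}\label{enlarge}
Let $D\subset O_i$ be a ball of capacity $t$, and $W$ a neighbourhood of
$D$. For all $t'>t$ close enough to $t$, there is an $i$-smooth ball in $W$
of capacity $t'$ whose interior contains $D$.
\end{lem}

\begin{proof}
Let $f:B(t)\to\phi_j(D)$ parametrize $D$. Shrink $W$ to an open subset of
$O_i\cap O_j$ of diameter less than $\delta$, such that
$\phi=\phi_i\phi_j^{-1}$ is a uniform limit of symplectic embeddings
$\psi$ on $\phi_j(W)$. Extend $f$ to an embedding $B(t')\to\phi_j(W)$. For
$\psi$ close to $\phi$, the image of $\psi f$ lies in $\phi_i(W)$.
Moreover, over every point of $\phi_i(D)$ the map $\psi f$ has the same
degree as $\phi f$, namely $\pm1$. So $\phi_i^{-1}\psi f(B(t'))$ is the
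required ball.
\end{proof}

Since $\psi f$ preserves orientation, this degree is $+1$. Thus the atlas
orients $M$.

Fix $\lambda>0$ and put $a_1=5\lambda$, $a_3=2\lambda$. For $k=1,3$ and
$W\subset M$ open, let $\cQ_k(W)$ be the set of $k$-tuples
$q=(q_1,\dots,q_k)$ of disjoint balls in $W$ with capacities in
$(a_k,a_k+\lambda)$. Order it by inclusion of corresponding balls, and put
$$X_k(W)=\hocolim_{q\in\cQ_k(W)}\ q_1^\circ\times\dots\times q_k^\circ .$$
We use the standard bar construction, so $X_k(W)$ is a functor of $W$, with
an action of $\fS_k$ and an equivariant map to $\Conf_k(W)$. Its projection
to the nerve $|\cQ_k(W)|$ is an equivalence. Note that no chart is
preferred in this definition.

\begin{prop}\label{compare}
Let $W\subset O_i$ be open, of diameter less than $\delta$. There are
equivalences
$$\cE_k(a_k,\phi_i(W))\longleftarrow Z^i_k(W)\longrightarrow X_k(W).$$
They are natural in $W$, equivariant under $\fS_k$, and compatible with the
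maps to $\Conf_k(W)$.
\end{prop}

\begin{proof}
Let $\cQ^i\subset\cQ=\cQ_k(W)$ consist of the tuples of $i$-smooth balls.
Let $A\subset\cQ$ be finite. By Lemma~\ref{enlarge} and descending
induction on $A$, choose for each $q\in A$ a tuple $q^+\in\cQ^i$ whose
interiors contain the balls of $q$, such that $q^+\le r^+$ whenever
$q\le r$. The relation $q\le q^+$ gives a homotopy moving $|A|$ into
$|\cQ^i|$, during which $|A\cap\cQ^i|$ stays in $|\cQ^i|$. Hence
$|\cQ^i|\to|\cQ|$ is an equivalence.

For $q\in\cQ^i$, consider the open subset
$$\cE_q=\prod_{m}\cE_1(a_k,\phi_i(q_m^\circ))\subset\cE_k(a_k,\phi_i(W)).$$
It is contractible by Proposition~\ref{balls}(1). Put
$Z_k^i(W)=\hocolim_{q\in\cQ^i}\cE_q$. Taking centres gives a map to
$X_k(W)$, which is an equivalence by the first paragraph.

For the other map we use \cite[Theorem~A.3.1]{L}: the homotopy colimit of a
diagram of open subsets of a space is equivalent to that space, provided
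that for each point the indices of the subsets containing it have
contractible nerve. Given $x\in\cE_k(a_k,\phi_i(W))$, extend its balls
slightly. This shows that $\{q:x\in\cE_q\}$ is non-empty and directed
downwards, so its nerve is contractible.
\end{proof}

Our presentation of $M$ is the poset $\cB=\cQ_1(M)$, together with the map
$X_1(M)\to M$. We need only the following weak form of Morita invariance.

\begin{prop}\label{section}
For $\lambda$ small enough, $X_1(M)\to M$ has a section up to homotopy.
\end{prop}

\begin{proof}
Choose $0<r_0<r_1<\dots<r_5=\delta$, starting from $r_5$, so that every
subset of diameter at most $2r_m$ lies in the interior of a ball of
diameter less than $r_{m+1}$. Take a finite open cover $\{W_\alpha\}$ of
mesh less than $r_0$ and multiplicity at most $5$. Let $N$ be the poset of
non-empty index sets $\sigma$ with
$\bigcap_{\alpha\in\sigma}W_\alpha\neq\emptyset$.

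By induction on $|\sigma|$, choose the interior $U_\sigma$ of a ball of
diameter less than $r_{|\sigma|}$, containing all $W_\alpha$ with
$\alpha\in\sigma$ and all $U_\tau$ with $\tau\subsetneq\sigma$. This is
possible because those sets have a common point and diameters less than
$r_{|\sigma|-1}$. Take $\lambda$ so small that every $U_\sigma$ has
capacity greater than $5\lambda$.

By Propositions~\ref{compare} and~\ref{balls}(1), each $X_1(U_\sigma)$ is
contractible. So in the diagram of spaces over $M$
$$\hocolim_{\sigma\in N}U_\sigma\longleftarrow
\hocolim_{\sigma\in N}X_1(U_\sigma)\longrightarrow X_1(M)$$
the left arrow is an equivalence.

A partition of unity maps $M$ to the nerve of the cover, whose barycentric
subdivision is $|N|$. If $x$ maps into the closed simplex
$\sigma_0\subset\dots\subset\sigma_m$, then $x\in W_\alpha$ for
$\alpha\in\sigma_0$, so $x\in U_{\sigma_0}$. This defines a section of
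$\hocolim U_\sigma\to M$. Since $M$ has the homotopy type of a CW complex,
the section lifts up to homotopy through the left arrow.
\end{proof}

From now on we fix such a $\lambda$ and a homotopy section
$s:M\to X_1(M)$.

\section{The anticanonical $S^1$-bundle}

Let $V\in\cB$. Its capacity $t$ lies in $(5\lambda,6\lambda)$, so
$t/3<2\lambda<t/2$. By Propositions~\ref{compare} and~\ref{balls}(2), the
space $X_3(V^\circ)$ is equivalent to $U(2)$, and it satisfies the
conclusions of Corollary~\ref{frame}.

Fix $y\in\cE_3(2\lambda,B^\circ(5\lambda))$ and put
$g_\theta=\mathrm{diag}(e^{i\theta},1)$. Choose a chart $\phi_j$ in which
$V$ is smooth, and a symplectic parametrization $f:B(t)\to\phi_j(V)$. The
loop $\theta\mapsto fg_\theta y$ determines a generator $\gamma_V$ of
$H_1(X_3(V^\circ),\zz)$.

\begin{prop}\label{local}
For $V\subset V'$ in $\cB$, the maps
$$\Conf_2(V^\circ)\to\Conf_2(V'^\circ)\qquad\text{and}\qquad
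X_3(V^\circ)\to X_3(V'^\circ)$$
are equivalences. The second takes $\gamma_V$ to $\gamma_{V'}$.
\end{prop}

\begin{proof}
For $p\in V^\circ$, the inclusion $V^\circ\setminus p\to V'^\circ\setminus
p$ is a map of homotopy three-spheres, of degree $\pm1$ by excision. So the
first map is an equivalence. By Corollary~\ref{frame}, the second is then
an isomorphism on $\pi_m$ for $m\geq2$. It remains to compare generators.

Consider a closed zigzag $q^1\geq r^1\le q^2\geq r^2\le\dots\le q^1$ in
$\cQ_3(V^\circ)$. Say that it \emph{carries} a loop of triples of balls if
the circle can be cut into consecutive arcs so that the moving balls lie in
the interiors of the balls of $q^m$ along the $m$-th arc, and of $r^m$ at
its end point. Every loop in $\cE_3(2\lambda,\phi_j(V^\circ))$ is carried
by a $j$-smooth zigzag. The loop and any such zigzag together define a loop
in $Z^j_3(V^\circ)$, so they correspond under Proposition~\ref{compare}.

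Choose a $j$-smooth zigzag carrying $fg_\theta y$. Let $\phi_i$ and $f'$ be
the chart and parametrization used for $V'$. Let $\psi$ be a symplectic
embedding which approximates $\phi_i\phi_j^{-1}$ near $\phi_j(V)$. If the
approximation is close enough, then $\psi f(B(5\lambda))\subset
\phi_i(V^\circ)$, and the loop $\psi fg_\theta y$, read in the chart
$\phi_i$, is carried by the same zigzag. It is therefore carried by the
homotopic $i$-smooth zigzag obtained from $q\mapsto q^+$.

Hence the image of $\gamma_V$ is the class of $\psi fg_\theta y$. By
Proposition~\ref{balls}(1) and the connectedness of $U(2)$, the
restrictions of $\psi f$ and $f'$ to $B(5\lambda)$ are symplectically
isotopic in $\phi_i(V'^\circ)$. So this class is $\gamma_{V'}$.
\end{proof}

If all arrows of a diagram of spaces are equivalences, then the homotopy
fibres of its homotopy colimit over the nerve are the spaces of the diagram
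\cite[\S1]{Q}. Apply this to $V\mapsto X_3(V^\circ)$ and
$V\mapsto\Conf_2(V^\circ)$. Replace the two projections to $|\cB|$
functorially by fibrations, and pull back along
$M\xrightarrow{s}X_1(M)\to|\cB|$. We obtain a map of fibrations over $M$
$$F\longrightarrow T,$$
with fibres equivalent to $U(2)$ and $S^3$. On fibres it is an isomorphism
on $\pi_m$ for $m\geq2$. The group $\fS_3$ acts on $F$ over $M$.

The Borel construction $F_{h\fS_3}\to M\times B\fS_3$ again has fibre
$U(2)$. By Proposition~\ref{local} and Corollary~\ref{frame}, its monodromy
fixes the generator $\gamma$ of the fundamental group of the fibre. The
first stage of its Moore--Postnikov tower is thus an oriented circle
fibration. Such a fibration is equivalent to a principal $S^1$-bundle. So
we have a factorization
\begin{equation}\label{post}
F_{h\fS_3}\longrightarrow\widetilde Y\longrightarrow M\times B\fS_3
\end{equation}
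through an $S^1$-bundle $\widetilde Y$. The homotopy fibre of the first map
is the universal cover of a fibre of $F$, which is equivalent to $S^3$.

\begin{defn}
The restriction $\pi:Y\to M$ of $\widetilde Y$ to $M\times\{*\}$ is the
\emph{anticanonical $S^1$-bundle} of the presentation.
\end{defn}

We shall not need to know that $Y$ is independent of the choices made. The
name is justified by the smooth case.

\begin{prop}\label{smooth}
Suppose that some of the $\phi_i$ form a Darboux atlas for a smooth
symplectic structure $\omega$ on $M$, and that every set of diameter less
than $\delta$ lies in one of these charts. Then the Chern class of $Y$ is
$c_1(M,\omega)$.
\end{prop}

\begin{proof}
The $\omega$-smooth balls form a subposet of $\cB$ with equivalent nerve,
by the argument with $q\mapsto q^+$. On this subposet the equivalences of
Proposition~\ref{compare} do not depend on the Darboux chart, so they are
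natural in $V$. Let $\Fr$ denote the symplectic frame bundle. By
Proposition~\ref{balls}, the natural maps
$$\cE_3(2\lambda,V^\circ)\longleftarrow\Emb_1(5\lambda,V^\circ)
\longrightarrow\Fr(V^\circ),$$
given by $f\mapsto fy$ and $f\mapsto df(0)$, are equivalences. They match
$\gamma_V$ with the loop $df(0)g_\theta$. The homotopy colimit of the
$\Fr(V^\circ)$ is the pullback of $\Fr(M)$. As $s$ is a homotopy section,
$F$ is equivalent to $\Fr(M)$ over $M$. So $Y$ is the circle bundle of
$\Lambda^2_\cc TM$, with its usual orientation.
\end{proof}

\begin{cor}\label{chern}
Let $h:(M,\omega)\to(M',\omega')$ be a homeomorphism of closed symplectic
four-manifolds such that $h$ and $h^{-1}$ are symplectic homeomorphisms in
Darboux charts. Then $h^*c_1(M',\omega')=c_1(M,\omega)$.
\end{cor}

\begin{proof}
The two Darboux atlases together form a topological symplectic atlas on
$M$. For small $\delta$, Proposition~\ref{smooth} applies to both, with the
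same $Y$.
\end{proof}

\section{Euler classes}

In this section cohomology has coefficients in $\ff_3$ unless stated
otherwise, and $P^1$ is the first Steenrod power. Let $\xi$ be an oriented
$S^3$-fibration, with Thom class $\Theta$ and Euler class $e(\xi)$. Its Wu
class $w(\xi)$, of degree $4$, is defined by $P^1\Theta=w(\xi)\Theta$.
Restricting to the base gives
\begin{equation}\label{wu}
P^1e(\xi)=w(\xi)\,e(\xi).
\end{equation}

\begin{lem}\label{tangent}
The fibration $T$ is oriented, with $w(T)=0$ and
$\langle e(T),[M]\rangle=\chi(M)$ in $\ff_3$.
\end{lem}

\begin{proof}
Let $\Theta\in H^4(M\times M,\Conf_2(M))$ be the Thom class of the diagonal
$\Delta$. Pull it back along
$$\hocolim_{V\in\cB}\big(V^\circ\times V^\circ,\Conf_2(V^\circ)\big)
\longrightarrow\big(M\times M,\Conf_2(M)\big).$$
It restricts to a generator for each $V$, so it gives a Thom class for $T$.
The diagonal map $X_1(M)\to\hocolim V^\circ\times V^\circ$ is an
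equivalence over $|\cB|$, and $s$ is a homotopy section. Hence
$e(T)=\Delta^*\Theta$, which evaluates to $\chi(M)$.

The operation $P^1$ vanishes on $H^*(M)$ for degree reasons, hence on
$H^*(M\times M)$ by the Cartan formula. By duality, the map
$H^8(M\times M,\Conf_2(M))\to H^8(M\times M)$ is an isomorphism. So
$P^1\Theta=0$.
\end{proof}

\begin{prop}\label{square}
There exist $\beta\in H^2(Y)$ and $\epsilon=\pm1$ such that
$2\pi^*e(T)=\epsilon\beta^2$.
\end{prop}

\begin{proof}
Let $C\subset\fS_3$ be the subgroup of order $3$. The Chern class of
$\widetilde Y$ lies in
$$H^2(M\times B\fS_3,\zz)=H^2(M,\zz)\oplus\zz/2,$$
and the second summand restricts to zero on $BC$. So the restriction of
$\widetilde Y$ to $M\times BC$ is $Y\times BC$. From~(\ref{post}) we get an
$S^3$-fibration
$$\xi:\ F_{hC}\longrightarrow Y\times BC .$$
Over $Y\times\{*\}$ it is $F\to Y$. The map $F\to T$ identifies this
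restriction with $\pi^*T$, because it is an equivalence on the universal
cover of each fibre of $F$. As $C$ has odd order, $\xi$ is oriented.

Write $H^*(BC)=\ff_3[u]\otimes\Lambda(v)$, where $u$ has degree $2$ and $v$
has degree $1$. Then $P^1u=u^3$ and $P^1v=0$. For some $V\in\cB$, the total
space of $\xi$ over $\{*\}\times BC$ maps over $BC$ to $X_3(V^\circ)_{hC}$,
and from there to $\Conf_3(V^\circ)_{hC}$. The group $C$ acts freely on
$\Conf_3(V^\circ)$, so the last space is equivalent to a finite-dimensional
manifold. Thus a power of $u$ vanishes on this total space. By the Gysin
sequence, the restriction of $e(\xi)$ to $BC$ is non-zero. It is therefore
$\epsilon u^2$ with $\epsilon=\pm1$.

We now work modulo the ideal $(v)$, which $P^1$ preserves. Put
$e=\pi^*e(T)$. Since $w(T)=0$, we can write
$$e(\xi)=\epsilon u^2+\beta u+e,\qquad w(\xi)=\kappa u^2+\nu u,$$
with $\beta,\nu\in H^2(Y)$ and $\kappa\in\ff_3$. Equation~(\ref{wu})
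becomes
$$2\epsilon u^4+\beta u^3+\beta^3u+P^1e
=(\kappa u^2+\nu u)(\epsilon u^2+\beta u+e).$$
The coefficient of $u^4$ gives $\kappa=2$. That of $u^3$ gives
$\nu=-\epsilon\beta$. That of $u^2$ gives $2e-\epsilon\beta^2=0$.
\end{proof}

The answer to the question of the Introduction follows.

\begin{them}\label{main}
Let $M$ be a closed connected topological symplectic four-manifold with
$H^2(M,\ff_3)=0$. Then $\chi(M)$ is divisible by $3$. In particular, $S^4$
admits no topological symplectic structure, and neither does any closed
four-manifold with the mod~$3$ homology of $S^4$.
\end{them}

\begin{proof}
The Chern class of $Y$ vanishes modulo $3$. By the Leray--Hirsch theorem,
$\pi^*$ is injective and
$$H^*(Y)=\pi^*H^*(M)\oplus\pi^*H^*(M)\,\eta$$
for a class $\eta$ of degree $1$. Since $H^2(M)=0$, the class $\beta$ of
Proposition~\ref{square} is a multiple of $\eta$. As $\eta^2=0$, we get
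$\beta^2=0$, and so $e(T)=0$. By Lemma~\ref{tangent}, $3$ divides
$\chi(M)$. A mod~$3$ homology four-sphere has $\chi=2$.
\end{proof}

\end{document}
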